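\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bX}{\mathbf X}
\newcommand{\bM}{\mathbf M}
\newcommand{\eps}{\epsilon}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Id}{\operatorname{Id}}

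\begin{document}

\title{Mirror symmetry for real hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We calculate the wrapped Fukaya category of the complement of an arbitrary complexified real hyperplane arrangement, with no transversality hypothesis. It is the quotient of coherent sheaves on $[\BA^m/\mu_2^m]$ by finitely many objects read off from the oriented matroid. This recovers Nadler's mirror equivalence for pairs of pants, and gives a noncommutative mirror for the moduli spaces $M_{0,n}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to extend Nadler's homological mirror equivalence for higher-dimensional pairs of pants~\cite{N} to the complement of any real hyperplane arrangement. The hyperplanes may be any in number, and may meet with any multiplicity.

The theorem of~\cite{N}, whose one-dimensional case goes back to~\cite{AAEKO}, has already been generalized in two directions. Gammage-Shende~\cite{GS}, together with Zhou~\cite{Z}, treated generic hypersurfaces in tori, and Morimura-Sibilla-Zhou~\cite{MSZ} treated generic complete intersections (see also~\cite{K} for their skeleta). Lekili-Polishchuk~\cite{LP1, LP2} studied generic arrangements by way of symmetric products. In the work closest to ours, Lee-Li-Liu-Mak~\cite{LLLM} calculated a partially wrapped category for real affine arrangements with normal crossings. All of these results require transversality, which fails already for the braid arrangement. We remove this hypothesis, and calculate the fully wrapped category.

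\subsection{Arrangements and their mirrors}

Fix a field $k$. We write $\Coh$ for bounded coherent complexes and $\cW$ for the wrapped Fukaya category. All of our categories, quotients included, are pretriangulated and idempotent complete. By~\cite[Theorem 1.4]{GPS3}, calculating $\cW$ is equivalent to calculating the wrapped microlocal sheaves of~\cite{N}.

Any essential arrangement of $m$ real affine hyperplanes is cut out by the coordinate hyperplanes on an affine subspace
$$
L = a + W \subset \BR^m
$$
on which no coordinate is constant. Here $W$ is a linear subspace of dimension $n\geq 1$. The complement of the complexified arrangement is
$$
M = L_\BC \cap (\BC^\times)^m
$$
We give $M$ the Stein structure $\sum_i (|z_i|^2 + |z_i|^{-2})$, the trivial background class, and the grading defined by $d^nz/z_1\cdots z_m$, where $d^nz$ is a constant real volume form on $L$.

By a {\em tope}, we will mean the sign vector $\sigma\in\{+,-\}^m$ of a chamber of $L$. By a {\em face} of $W$, we will mean the sign vector $F\in\{+,0,-\}^m$ of a point of $W$. We say $\sigma$ {\em extends} $F$ if $\sigma_i = F_i$ whenever $F_i\neq 0$.

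For the $B$-model, introduce the stack
$$
\fX = [\BA^m/\mu_2^m]
$$
Its coherent sheaves are finitely generated modules over $S = k[t_1,\ldots,t_m]$ graded by $\{+,-\}^m$, with $t_i$ reversing the $i$th sign. Let $\cO(\sigma)$ be the free module generated in degree $\sigma$. For $\sigma$ extending $F$, set
$$
\cO_F(\sigma) = \cO(\sigma)/(t_i \,|\, F_i\neq 0)
$$

\begin{defn}
1) Let $\cN_L\subset\Coh(\fX)$ be the thick subcategory generated by the $\cO(\sigma)$ with $\sigma$ not a tope.

2) Let $\cK_L\subset \Coh(\fX)$ be the thick subcategory generated by $\cN_L$ and the $\cO_F(\sigma)$ with $F$ a nonzero face of $W$.
\end{defn}

\begin{thm}[Theorem~\ref{thm:main} below]\label{thm:intro}
For every real arrangement, there is an equivalence of $\BZ$-graded categories
$$
\cW(M) \simeq \Coh(\fX)/\cK_L
$$
taking the chamber with sign vector $\sigma$ to $\cO(\sigma)$. It is a localization of an equivalence
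$$
\cW(M,\ff)\simeq \Coh(\fX)/\cN_L
$$
for a stop $\ff$ lying in the imaginary directions at infinity.
\end{thm}

\begin{corollary}
The category $\cW(M)$ is split-generated by the real chambers, and depends only on the affine oriented matroid of the arrangement.
\end{corollary}

When $L$ is the hyperplane $\sum_i x_i = 1$, the variety $M$ is the pair of pants. In this case the quotient is coherent sheaves on the union of the coordinate hyperplanes in $\BA^{n+1}$ (Proposition~\ref{prop:pants}), which is the mirror found in~\cite{N}. In general, Floer cohomology between chambers in $\cW(M,\ff)$ is the homology of explicit finite posets (Proposition~\ref{prop:homs}). We spell out the case of $M_{0,n}$ in Example~\ref{ex:m0n}.

\begin{remark}
The convolution algebras appearing in~\cite{LLLM} originate in~\cite{BLPW}, and are built from the quiver of a cube by killing the idempotents of infeasible sign vectors. Our quotient by $\cN_L$ is a derived version of this construction. Without normal crossings, the derived and underived quotients differ (Example~\ref{ex:three}).
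\end{remark}

\subsection{Degenerations}

Let us outline the proof. We begin with the torus $(\BC^\times)^m$, stopped in the imaginary directions. It is a product of cylinders, with mirror $\fX$. This is a double cover, in each factor, of the starting point of~\cite{N}.

We equip the torus with K\"ahler potentials whose critical points can be listed. As in Varchenko's theorem~\cite{V}, convexity gives one critical point in each real orthant. We then stiffen the potential in the directions normal to $L$. The critical points in the orthants missed by $L$ escape to infinity, and if $L$ has normal crossings, what remains is a stabilization of $M$.

A general arrangement is a Weinstein subdomain of a nearby translate with normal crossings, and the missing cocores are the chambers that collapse. The use of Viterbo restriction to describe a special fiber appears, for singular hypersurfaces, in Jeffs~\cite{J}. Our Floer-theoretic input is the theory of Ganatra-Pardon-Shende~\cite{GPS1, GPS2}.

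\begin{remark}
One would like a formula for every complex arrangement, and we do not obtain one. Our argument uses the Lagrangian fibration by imaginary parts, so the equations must be real. It does reach some arrangements with no real form, by passing to covers (Corollary~\ref{cor:covers}). We also do not claim that the quotient in Theorem~\ref{thm:intro} is always coherent sheaves on a variety.
\end{remark}

\section{Noncommutative $B$-model}

This section collects the algebra we need, and compares our mirror with that of~\cite{N}.

\subsection{Feasible sign vectors}

Let $\sigma$ extend a sign vector $F\in\{+,0,-\}^m$. We say $(F,\sigma)$ is {\em feasible} if some $x\in L$ satisfies $\sigma_ix_i>0$ for all $i$ with $F_i=0$.

\begin{lemma}\label{lem:koszul}
1) If $(F,\sigma)$ is not feasible, then $\cO_F(\sigma)\in\cN_L$.

2) In the definition of $\cK_L$, it suffices to take nonzero faces of minimal support.
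\end{lemma}

\begin{proof}
The Koszul resolution of $\cO_F(\sigma)$ involves only those $\cO(\sigma')$ with $\sigma'$ equal to $\sigma$ where $F$ vanishes. This proves 1). For 2), any nonzero face $F$ agrees with a face $F'$ of minimal support wherever $F'$ is nonzero. Resolve $\cO_F(\sigma)$ by the Koszul complex over $S/(t_i\,|\,F'_i\neq 0)$.
\end{proof}

\subsection{Pairs of pants}

\begin{prop}\label{prop:pants}
For $L=\{x_1+\cdots+x_m=1\}$, there is an equivalence
$$
\Coh(\fX)/\cK_L\simeq \Coh(\{s_1\cdots s_m=0\}\subset\BA^m)
$$
\end{prop}

\begin{proof}
Write $+$ and $-$ for the constant sign vectors. The only non-tope is $-$, and the nonzero faces of $W$ are the $F$ containing both signs.

For such $F$, the module $\cO_F(\sigma)$ vanishes in the degrees $+$ and $-$. Conversely, a module vanishing in these degrees is filtered by modules $\cO(\sigma)/\mathfrak p$, with $\mathfrak p$ prime in the graded sense. Set $J=\{i\,|\,t_i\in\mathfrak p\}$. Then $\cO(\sigma)/\mathfrak p$ is nonzero in exactly the degrees agreeing with $\sigma$ on $J$, so $F=\sigma|_J$ contains both signs. It is perfect over $S/(t_i\,|\,i\in J)$, and so is split-generated by the $\cO_F(\sigma')$.

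Thus dividing by the $\cO_F(\sigma)$ gives the bounded derived category of finitely generated modules over
$$
\cB=\operatorname{End}(\cO(+)\oplus\cO(-))\simeq
\begin{pmatrix} S_0 & S_0\\ wS_0 & S_0\end{pmatrix}
$$
where $S_0=k[s_1,\ldots,s_m]$, $s_i=t_i^2$, and $w=s_1\cdots s_m$.

Let $e$ be the idempotent of $\cO(-)$. The ring $e\cB e=S_0$ is regular, the modules $\cB e$ and $e\cB$ are free over it, and $\cB e\otimes_{S_0}e\cB\to\cB$ is injective. Hence $\cB e\cB$ is a stratifying ideal~\cite{CPS}, and the derived category decomposes semiorthogonally into the part generated by $\cB e$ and the derived category of $\cB/\cB e\cB=S_0/(w)$.
\end{proof}

\subsection{Morphisms}

For $d\in\BZ_{\geq0}^m$, write $(-1)^d\sigma$ for the sign vector with entries $(-1)^{d_i}\sigma_i$. Introduce the finite poset
$$
\cP(\sigma,d)=\{e\in\BZ^m \,|\, 0\leq e\leq d,\ (-1)^e\sigma \text{ is not a tope}\}
$$

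\begin{prop}\label{prop:homs}
In the quotient $\Coh(\fX)/\cN_L$, we have
$$
H^j\Hom(\cO(\tau),\cO(\sigma))\simeq\bigoplus_{(-1)^d\sigma=\tau}\tilde H_{-j-1}(\cP(\sigma,d);k)
$$
where the empty poset has $\tilde H_{-1}=k$.
\end{prop}

\begin{proof}
Morphisms in the quotient are calculated by the bar complex over the objects $\cO(\sigma')$, with $\sigma'$ not a tope~\cite{D}. It is graded by the total exponent $d$ of the monomials in $t$. The summand of exponent $d$ has a basis consisting of $t^d$ in degree $0$, and the chains $e_0\leq\cdots\leq e_l$ in $\cP(\sigma,d)$ in degree $-l-1$. This is the augmented chain complex of the nerve.
\end{proof}

\begin{example}\label{ex:three}
For three concurrent lines $L=\{x_1+x_2+x_3=0\}$, take $\sigma=(+,+,-)$ and $d=(1,1,1)$. Then $\cP(\sigma,d)$ consists of two incomparable points. So there is a morphism of degree $-1$ between opposite chambers, which the underived quotient does not see.
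\end{example}

\section{Fibered $A$-models}

\subsection{Weinstein pairs}

A Liouville pair $(N,\ff)$ is a Liouville domain $N$ with a Liouville hypersurface $\ff\subset\partial N$. Up to deformation, it is the same as a Liouville sector~\cite[Lemma 2.32]{GPS1}. We call the pair Weinstein if both Liouville fields are gradient-like for Morse functions, their critical cocores are properly embedded, and those of $N$ avoid $\ff$. By cocores, we will always mean critical cocores. The linking disks are the products of the cocores of $\ff$ with a cotangent fiber in the collar $\ff\times T^*\BR$ of the sector.

We will use the following results of~\cite{GPS2}.

\medskip

(W1) A deformation of Liouville pairs induces an equivalence of wrapped categories, matching the Lagrangians in any accompanying isotopy (Section 1.1).

(W2) The category of a Weinstein pair is generated by its cocores and linking disks (Theorem 1.13).

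(W3) For a Weinstein subdomain $\ff'\subset\ff$, possibly empty, $\cW(N,\ff')$ is the quotient of $\cW(N,\ff)$ by the linking disks of the cocores outside $\ff'$ (Theorem 1.20).

(W4) If $(N,\ff')$ is obtained from $(N',\ff')$ by attaching handles away from $\ff'$, then $\cW(N',\ff')$ is the quotient of $\cW(N,\ff')$ by the new cocores. The quotient functor preserves the old cocores.

(W5) For Weinstein sectors, the K\"unneth functor, taking a pair of Lagrangians to their product, is an equivalence (Theorem 1.5 and Corollary 1.18).

\medskip

Statement (W4) is Viterbo restriction. In the presence of a stop, it follows one handle at a time from~\cite[Corollary 1.29]{GPS2}. A subcritical handle gives a fully faithful functor, which is an equivalence by (W2). A critical handle gives a pushout, in which the attaching sphere is an additional stop. Dividing by the cocore is then dividing by the linking disk of that sphere, which removes it from the stop.

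\subsection{Setup}

Fix a smooth function $\chi:\BR_{>0}\to\BR_{\geq0}$ such that $\chi=0$ on $[1,\infty)$, and $r\chi'(r)$ is negative and nondecreasing on $(0,1)$. Then $\chi$ is convex and tends to infinity at $0$. The function $\chi(z)=\chi(|z|)$ is subharmonic on $\BC^\times$, and we write $\chi_x,\chi_y$ for its partial derivatives.

Let $E$ be either $W$ or $\BR^m$, identified with its dual by the standard inner product. Let $G$ be a positive semidefinite endomorphism of $E$. For $(y,p)\in T^*E$, set
$$
x=a+Gp \qquad z=x+\sqrt{-1}\,y\in\BC^m
$$
Thus $x_i=a_i+\langle p,\xi_i\rangle$ for constant vectors $\xi_i\in E$. On the open subset $X\subset T^*E$ where all $z_i$ are nonzero, introduce
$$
\lambda=\langle p,dy\rangle+\sum_i\big(\chi_x(z_i)\,dy_i-\chi_y(z_i)\,dx_i\big)
\qquad
\phi=\tfrac12\langle p,Gp\rangle+\sum_i\chi(z_i)
$$

When $G$ is definite, $z$ identifies $X$ with $(a+E_\BC)\cap(\BC^\times)^m$. In this case $\phi$ is strictly plurisubharmonic, $\lambda=-d\phi\circ J$, and the Liouville field $Z$ is the gradient of $\phi$. The form $d\lambda$ is also symplectic in the one semidefinite case we will use, as checked in~\eqref{eq:Z} below.

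Note that $\phi$ and the coefficients of $\lambda$ do not change if we replace each $y_i$ by the nearest point of $[-1,1]$. Thus our estimates will be uniform in $y$.

The fibers of $y$ form a Lagrangian foliation. We use the grading it defines, twisted by $(z_1\cdots z_m)^{-1}$. This varies continuously in all of our families, and agrees with the grading fixed on $M$.

For a face $F$ of $E$, and $\sigma$ extending $F$, set
$$
c(F,\sigma)=\inf\Big\{\tfrac12\langle p,Gp\rangle+\sum_{F_i=0}\chi(x_i)\ \Big|\ \sigma_ix_i>0\text{ whenever }F_i=0\Big\}
$$
with the value $\infty$ if there is no such $p$.

\begin{lemma}\label{lem:values}
If $G$ is definite, every critical value of $\phi$ is one of the $c(F,\sigma)$.
\end{lemma}

\begin{proof}
The derivative of $\phi$ along the dilation of $y$ is $\sum_i\chi'(|z_i|)y_i^2/|z_i|$, and each term is nonpositive. So at a critical point, $|z_i|\geq1$ whenever $y_i\neq0$. Let $F$ be the sign vector of $y$. Then $p$ is a critical point of the convex function defining some $c(F,\sigma)$.
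\end{proof}

\subsection{Boxes}\label{s:boxes}

To obtain a Liouville pair, we must cut off the variable $y$.

\begin{defn}
A {\em gauge} is a smooth function $\rho:E\setminus0\to\BR_{>0}$, homogeneous of degree one, such that $\xi_i\rho=0$ on a conic neighborhood of $\{y_i=0\}$, for each $i$.

A {\em box} is a set $B=\{\rho\leq R\}$, with $R$ so large that $\xi_i\rho=0$ near $\{\rho\geq R/2,\ |y_i|\leq1\}$.
\end{defn}

Gauges form a convex set. To construct them, suppose first that $G$ is definite. By a flat, we mean an intersection $Y$ of $E$ with coordinate hyperplanes. Let $\pi_Y:E\to Y$ be the orthogonal projection for the metric $G^{-1}$. Its kernel is spanned by the $\xi_i$ with $y_i|_Y=0$. Call a function {\em adapted} if it factors through $\pi_Y$ near each flat $Y$. A gauge is then the same as a positive adapted function on $E\setminus 0$ that is homogeneous of degree one.

Adapted functions are built by induction, in the manner of Thom-Mather control data. Suppose one is given near the flats of dimension less than $d$. For each flat $Y$ of dimension $d$, keep its restriction near the smaller flats, extend it arbitrarily over $Y$, and pull it back by $\pi_Y$ to a thin neighborhood. Distinct flats of dimension $d$ meet only in smaller flats, and
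\begin{equation}\label{eq:nested}
\pi_{Y'}\pi_Y=\pi_{Y'}\qquad Y'\subset Y
\end{equation}
so the definitions agree on overlaps. Using homogeneous functions and conic neighborhoods, we obtain gauges. The construction works in smooth compact families of projections satisfying~\eqref{eq:nested}.

Let $\Pi$ and $\Pi^\perp$ be the standard orthogonal projections of $\BR^m$ onto $W$ and $W^\perp$.

\begin{lemma}\label{lem:gauge}
For $E=\BR^m$ and $G_s=\Pi+s\Pi^\perp$, there is a smooth family of gauges over $s\in[0,1]$.
\end{lemma}

\begin{proof}
Let $\iota:\BR^I\to\BR^m$ be a coordinate inclusion. For $s>0$, the projection onto the flat $\ker\iota^T$ is $1-G_s\iota(\iota^TG_s\iota)^{-1}\iota^T$. Let $e$ be an eigenvector of $\iota^T\Pi\iota$ with eigenvalue $\mu$. Then
$$
G_s\iota(\iota^TG_s\iota)^{-1}e=\frac{G_s\iota e}{(1-s)\mu+s}
$$
This is smooth at $s=0$ if $\mu>0$. If $\mu=0$, then $\Pi\iota e=0$, and it equals $\iota e$. So the projections extend smoothly to $s=0$. By continuity, they still satisfy~\eqref{eq:nested} and kill the relevant $\xi_i$.
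\end{proof}

Now fix a box, and a semidefinite $A$ with $G+A$ definite. Unless stated otherwise, $A=0$. Set
$$
\psi=\phi+\tfrac12\langle p,Ap\rangle
$$
Call $C\in\BR$ {\em admissible} if $Z\psi>0$ along $\{\psi=C\}$.

Over $\{\rho\geq R/2\}$, let $v$ be the vector field translating $p$ by $d\rho$. It preserves $z_i$ wherever $|y_i|\leq1$. Hence $i_vd\lambda=d\rho$ and $\lambda(v)=0$, and so $Z\rho=0$. For admissible $C$, introduce
$$
N=\{\psi\leq C,\ \rho\leq R\}\qquad \ff=N\cap\{\rho=R,\ v\psi=0\}
$$
We have $v\psi=\langle p,(G+A)d\rho\rangle$ and $v(v\psi)>0$. So $\ff$ is transverse to the characteristics of $\{\rho=R\}$, and hence symplectic. Its Liouville field differs from $Z$ by a multiple of $v$. Since $v\psi=0$ along $\ff$, it points outward along $\{\psi=C\}$.

Choose a vector field $\zeta$ on $B$ pointing outward along $\partial B$, and set
$$
\lambda_\eps=\lambda-\eps\, d\langle p,\zeta\rangle
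$$
Its Liouville field satisfies $Z_\eps\rho=\eps\,\zeta\rho$. Thus for small $\eps>0$, after shrinking $\ff$ slightly and rounding the corner, we obtain a Liouville pair
$$
\bX(C)=(N,\ff)
$$
It varies smoothly with the data so long as $C$ remains admissible. In particular, up to deformation, it is independent of $\rho,R,\zeta,\eps$.

\begin{remark}\label{rem:sector}
Suppose the vector field $(G+A)d\rho$ annihilates $y_i$ and commutes with $\xi_i$ wherever $|y_i|\leq1$ and $\rho\geq R/2$. This is automatic when $A=0$. Then its cotangent lift preserves $\lambda$ and has Hamiltonian $v\psi$, so that $Z(v\psi)=v\psi$. Hence the completion of $(N,\lambda)$ along $\{\psi=C\}$ is a Liouville sector, and $\bX(C)$ is the associated pair.
\end{remark}

\subsection{Leaves}

Call $y\in E$ {\em good} if each $y_i$ is either zero or of absolute value greater than $1$. Let $F$ be the sign vector of a good point $y$. For $\sigma$ extending $F$, define the {\em leaf}
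$$
\Lambda_F(\sigma)=\{p\in T^*_yE\,|\,\sigma_ix_i>0\text{ whenever }F_i=0\}
$$
The form $\lambda$ vanishes on it, and $\psi$ restricts to a proper strictly convex function. When $A=0$, its minimum is $c(F,\sigma)$.

If the minimum is less than $C$, the leaf meets $N$ in a Lagrangian disk with Legendrian boundary. Taking $y$ inside the box and $\zeta(y)=0$, we obtain an object of $\cW(\bX(C))$. The good points with a given sign vector form a convex set, and the box can be enlarged. So up to shift, the object depends only on $(F,\sigma)$. It is preserved by any deformation in which the minimum stays below $C$.

\subsection{Handles}

\begin{prop}\label{prop:handles}
Let $G$ be definite, and let $C'<C$ be distinct from all $c(F,\sigma)$.

1) The pair $\bX(C)$ deforms to a Weinstein pair. Its cocores are the leaves with $c(F,\sigma)<C$, and its linking disks are those among them with $F\neq0$. Each such leaf occurs, possibly more than once.

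2) The category $\cW(\bX(C'))$ is the quotient of $\cW(\bX(C))$ by the leaves with $C'<c(F,\sigma)<C$. The quotient functor preserves the other leaves.
\end{prop}

\begin{proof}
We measure lengths with the metric $G^{-1}$, and use it to regard $p$ as a vector. Fix a gauge and set $B_1=\{\rho\leq1\}$. Choose an adapted function $h$ on $B_1$ so that $g=h-|y|^2/2$ has the following properties.

\medskip

a) Its gradient points outward along $\partial B_1$.

b) For $Q=B_1$ or $\partial B_1$, and each flat $Y$, its restriction to $Q\cap Y$ is Morse.

c) This restriction has a local maximum in each face that is open in $Y$ and meets $Q$.

\medskip

Such a choice is provided by the induction of Section~\ref{s:boxes}. Indeed, near a flat $Y$ we have
\begin{equation}\label{eq:normal}
g=g\circ\pi_Y-\tfrac12|y-\pi_Yy|^2
\end{equation}
so a) and b) pass from $Y$ to a neighborhood of it. On the rest of each larger flat, we are free to choose $g$.

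Now replace $B_1$ by $B=RB_1$, and $g$ by $R^2g(y/R)$. For $R$ large, the critical points in b) are good. Moreover, given $y\in B$, let $Y$ be the flat cut out by the coordinates with $|y_i|\leq1$. Then~\eqref{eq:normal} holds near $y$, and if $y\in\partial B$, the gauge factors through $\pi_Y$ near $y$.

Take $\zeta=\nabla g$, and let $Q$ be $B$ or $\partial B$. We identify $\ff$ with the locus in $T^*\partial B$ where $\phi\leq C$. The restriction of $\lambda_\eps$ is given by the same formula as before, with the gradient of $g|_{\partial B}$. So we can treat $N$ and $\ff$ together. We claim that for small $\eps$, the Liouville field is gradient-like for
$$
\Phi=\phi+\eps g-\tfrac\eps2\operatorname{Hess}(g|_Q)(p,p)
$$

The claim is local. Near $y\in Q$, with $Y$ as above and $V=\ker\pi_Y$, we have a Riemannian product $Q=(Q\cap Y)\times V$. Both $\lambda_\eps$ and $\Phi$ split as sums over the factors $T^*(Q\cap Y)$ and $T^*V$, and all of the terms involving $\chi$ belong to the second.

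On the first factor, the Liouville field is the fiberwise Euler field plus $\eps$ times the cotangent lift of $\nabla g$. For small $\eps$, the derivative of $\Phi$ along it is at least $|p|^2/2+\eps^2|dg|^2$. Its zeros are the critical points of $g|_{Q\cap Y}$ in the zero-section. They are nondegenerate, with the same index.

On the second factor, the Liouville field is the K\"ahler gradient of
$$
\tfrac{1+\eps}2|p|^2-\tfrac\eps2|y|^2+\sum_{y_i|_Y=0}\chi(z_i)
$$
Differentiating along the dilation of $y$, as in Lemma~\ref{lem:values}, shows that $y=0$ at any critical point. Along $y=0$, the function is proper and strictly convex on each chamber, so has a single critical point there. Its Hessian is positive in $p$. It is negative in $y$, since $\chi'\leq0$, and has no cross terms, by the symmetry $y\mapsto-y$. So the critical point is nondegenerate of index $\dim V$.

This proves the claim. Moreover, there is exactly one zero on each leaf over each critical point in b). For small $\eps$, it lies in $N$ if and only if $c(F,\sigma)<C$. It has critical index if and only if it lies over a local maximum. The form $\lambda_\eps$ vanishes on the leaf, and the backward flow contracts the leaf to the zero. Hence in the critical case the leaf is the cocore, and in particular the cocore is properly embedded.

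For $Q=\partial B$, the cotangent fiber in the collar is the direction of $v$. So the linking disks are the leaves over the corresponding points near $\partial B$. With c), this proves 1).

For 2), choose $\eps$ small enough for both levels. The Liouville fields point outward along $\{\phi=C'\}$, so $N'\subset N$ and $\ff'\subset\ff$ are Weinstein subdomains. Trajectories through $\ff'$ leave $N$, so the additional handles of $N$ are attached away from $\ff'$. Now apply (W3) and (W4).
\end{proof}

When $G$ is definite and $C$ exceeds every finite $c(F,\sigma)$, we write simply $\bX$ for $\bX(C)$. By Lemma~\ref{lem:values}, it is independent of $C$. For $E=W$ and $G=\Id$, we denote this pair by $\bM_L$. Its nonempty leaves are those with $(F,\sigma)$ feasible.

\section{Arrangements}

\subsection{Tori}

\begin{lemma}\label{lem:torus}
For $E=\BR^m$ and $G=\Id$, there is an equivalence $\cW(\bX)\simeq\Coh(\fX)$ taking $\Lambda_F(\sigma)$ to $\cO_F(\sigma)$ up to shift.
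\end{lemma}

\begin{proof}
For $m=1$, we have a cylinder with two stops on one boundary circle. It is generated by the two real rays (see for example~\cite{HKK}). Their chords wind around the puncture, one for each positive multiple of $\pi$. The chords have degree zero and compose by concatenation. So the endomorphism algebra is formal, and is that of $\cO(+)\oplus\cO(-)$.

The lines $y=\pm2$ are obtained from the rays by surgery along the two shortest chords. By~\cite[Proposition 1.12]{GPS2}, they give the two simple modules. Which is which depends on orientation conventions. The two possibilities differ by relabeling $y$ as $-y$, which preserves $W$ and affects nothing below.

For general $m$, take as gauge a smoothing of $\max_i|y_i|$. By Remark~\ref{rem:sector}, we obtain the product of $m$ copies of the above sector, and the leaves are products. Now apply (W5).
\end{proof}

\subsection{Compactness}

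We call $L$ {\em simple} if it is transverse to every coordinate subspace. A generic translate of any $L$ is simple.

\begin{lemma}\label{lem:compact}
Let $f_\nu=q_\nu+\sum_i\gamma_\nu(|z_i|)$, where $q_\nu\to q$ are real quadratic polynomials on $\BC^m$, and each $\gamma_\nu$ is a convex combination of $\chi$ and $r^{-2}$. Suppose $df_\nu$ vanishes on $W_\BC$ at $z^\nu\in(\BC^\times)^m$. Then neither of the following can occur.

1) We have $|z^\nu|\to\infty$ and $z^\nu/|z^\nu|\to\theta\in W_\BC$, with the quadratic part of $q$ positive at $\theta$.

2) The $z^\nu$ converge to a point of a coordinate hyperplane, and either $z^\nu\in L_\BC$, or $L$ is simple and $\operatorname{Re}z^\nu\in L$.
\end{lemma}

\begin{proof}
In case 1), the derivative of $q_\nu$ along $\theta$ tends to infinity. The other terms have bounded derivative, since $|z_i^\nu|\to\infty$ whenever $\theta_i\neq0$.

In case 2), let $I$ index the vanishing coordinates of the limit. There are $\theta^\nu\to0$ in $W_\BC$ with $\theta_i^\nu=z_i^\nu$ for $i\in I$. Under the first alternative, subtract the limit from $z^\nu$. Under the second, note that $W\to\BR^I$ is surjective. Then
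$$
df_\nu(\theta^\nu)=\sum_{i\in I}|z_i^\nu|\,\gamma_\nu'(|z_i^\nu|)+o(1)
$$
is bounded above by a negative constant.
\end{proof}

\subsection{Simple arrangements}

\begin{prop}\label{prop:simple}
If $L$ is simple, there is an equivalence $\cW(\bM_L)\simeq\Coh(\fX)/\cN_L$ taking each feasible leaf $\Lambda_F(\sigma)$ to $\cO_F(\sigma)$ up to shift.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:torus}, we may assume $W\neq\BR^m$. Consider the function on $(\BC^\times)^m$ given by
$$
f=\tfrac12|\Pi(x-a)|^2+\sum_i\chi(z_i)
$$
and write $d_Wf$ for its derivative along $W_\BC$. Apply Lemma~\ref{lem:compact}, after truncating $y$ to $[-1,1]^m$. We find $C$ such that $d_Wf\neq0$ wherever $x\in L$ and $f\geq C-1$. Increase $C$ so that each chamber of $L$ contains a point with $f<C$.

Take $E=\BR^m$ and $G_s=\Pi+s\Pi^\perp$, with the gauges of Lemma~\ref{lem:gauge}. Write $\bX_s$ for the resulting pairs, and $p_\perp=\Pi^\perp p$. Then
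$$
\phi=f+\tfrac s2|p_\perp|^2\qquad \operatorname{dist}(x,L)=s|p_\perp|
$$

\medskip

{\em Step 1: removing the infeasible orthants.} For $s>0$, the pair $\bX_s$ is a deformation of $\bX_1$, so its category is given by Lemma~\ref{lem:torus}.

If $(F,\sigma)$ is feasible, then $c(F,\sigma)<C$ for all $s$. To see this, evaluate at $p=x-a$, for one of the chosen points $x\in L$. If it is not feasible, then by transversality $L$ also misses the closed polyhedron where $\sigma_ix_i\geq0$ for all $i$ with $F_i=0$. So $L$ lies at some distance $\delta>0$ from it, and $c(F,\sigma)\geq\delta^2/2s$.

Thus for all small $s>0$, Proposition~\ref{prop:handles} and Lemma~\ref{lem:koszul} give
$$
\cW(\bX_s(C))\simeq\Coh(\fX)/\cN_L
$$
with the feasible leaves going to the $\cO_F(\sigma)$.

\medskip

{\em Step 2: passing to $s=0$.} Introduce the diagonal matrix $H\geq0$ with entries $\Delta\chi(z_i)$. Regard $\chi_x,\chi_y$ as vectors with entries $\chi_x(z_i),\chi_y(z_i)$, and set
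$$
b=p+\chi_x\qquad K=(1+G_sH)^{-1}G_s
$$
We have $d\lambda=\sum_i((1+HG_s)dp)_i\wedge dy_i$. This is symplectic for all $s\geq0$, since $HG_s$ has nonnegative eigenvalues. Solving for the Liouville field gives
\begin{equation}\label{eq:Z}
Zp=b-HKb\qquad Zy=K\chi_y\qquad Z\phi=\langle b,Kb\rangle+\langle\chi_y,K\chi_y\rangle
\end{equation}
Note also that $K=G_s^{1/2}(1+G_s^{1/2}HG_s^{1/2})^{-1}G_s^{1/2}\geq G_s/(1+\|H\|)$.

Take $A=\eta\Pi^\perp$ with $\eta\geq0$, so that $\psi=f+\frac{s+\eta}2|p_\perp|^2$. We claim $C$ is admissible whenever $s+\eta$ is positive and small.

On $\{\psi\leq C\}$, the $z_i$ are bounded away from zero. Hence $H,\chi_x,\chi_y$ are bounded, uniformly in $s,\eta$. So is $G_sp$, and therefore so is $Kb$. Thus $Zp=p+O(1)$. Since $|d_Wf|^2=|\Pi b|^2+|\Pi\chi_y|^2$, we obtain constants $c_1,c_2>0$ with
\begin{equation}\label{eq:estimate}
Z\psi\geq c_1\big(|d_Wf|^2+(s+\eta)|p_\perp|^2\big)-c_2(s+\eta)
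\end{equation}
Along $\{\psi=C\}$, either $(s+\eta)|p_\perp|^2\geq2$, or $C-1\leq f\leq C$. In the latter case, note that $\operatorname{dist}(x,L)\leq\sqrt{2Cs}$. By the choice of $C$ and compactness, $|d_Wf|$ is then bounded below for small $s$. In either case~\eqref{eq:estimate} is positive, proving the claim.

So we may deform $\bX_s(C)$, along a segment in the $(s,\eta)$-plane, to the pair with $s=0$ and $\eta>0$ small.

\medskip

{\em Step 3: splitting off the normal directions.} At $s=0$, write $y=w+u$, with $w\in W$ and $u\in W^\perp$. The vectors $\xi_i$ now lie in $W$. For $\tau\in[0,1]$, replace $z$ in the definitions of $\lambda$ and $\psi$ by
$$
z^\tau=a+\Pi p+\sqrt{-1}\,(w+\tau u)
$$
For $\tau>0$, the coordinates $(\tau u,p_\perp/\tau)$ identify the resulting form with that for $\tau=1$. Hence $Z\phi$ is given by the same formula, and $Zp_\perp=p_\perp+O(\tau)$. At $\tau=0$ we have a product, and the same holds. So~\eqref{eq:estimate} remains valid with the same constants, and $C$ remains admissible.

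Let $\rho_W$ be a gauge for $\bM_L$, and let $\rho$ be a homogeneous smoothing of $\max(\rho_W(w),\kappa|u|)$. Arrange that $\rho$ is independent of $w$ where $\kappa|u|\geq2\rho_W$, and independent of $u$ where $\rho_W\geq2\kappa|u|$. Take $\kappa$ and $R$ large. Wherever $\rho\geq R/2$ and $\rho$ depends on $w$, the inequality $|w_i+\tau u_i|\leq1$ forces $|w_i|/\rho_W$ to be small. So $\xi_i\rho=0$ there. Thus $\rho$ is a gauge for $\tau=1$, to which we may pass by convexity, and the construction of Section~\ref{s:boxes} applies with this box for every $\tau$.

At $\tau=0$, Remark~\ref{rem:sector} applies. Since $C$ exceeds the critical values of $f|_{L_\BC}$, we obtain the product of the sector of $\bM_L$ with the cotangent bundle of a disk in $W^\perp$. By (W5), its category is $\cW(\bM_L)$.

Finally, consider a feasible leaf over a good point of $W$. Throughout Steps 2 and 3, it contains one of the chosen points $p=x-a$, at which $\psi<C$. So it is preserved by the deformations. At the end, it is the product of a leaf of $\bM_L$ with a cotangent fiber.
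\end{proof}

\subsection{Mirror symmetry}

Now let $L$ be arbitrary.

\begin{lemma}\label{lem:stein}
The Liouville domain underlying $\bM_L$ deforms to a Stein domain for $M$, through a deformation preserving the real chambers.
\end{lemma}

\begin{proof}
Take $\zeta$ to be the Euler field of $W$. Then $\lambda_\eps=-d\Phi_\eps\circ J$, for the strictly plurisubharmonic function
$$
\Phi_\eps=\tfrac{1-\eps}2|x-a|^2+\tfrac\eps2|y|^2+\sum_i\chi(z_i)
$$
which is exhausting on $M$ for $0<\eps<1$. Outside the box, $Z_\eps\rho=\eps\rho>0$, so there are no critical points. Over the box, Lemma~\ref{lem:compact} confines the critical points to a compact set independent of $\eps\in[0,1/2]$. So for large $C$ and small $\eps$, the domain $N$ contains all of them. The Liouville flow then deforms $N$ to a large sublevel set of $\Phi_\eps$.

Next, interpolate linearly between $\Phi_\eps$ and $\sum_i(|z_i|^2+|z_i|^{-2})$. By Lemma~\ref{lem:compact} again, the critical points stay in a compact set, so large sublevel sets form a family of Liouville domains. All of these functions are invariant under conjugation, so their Liouville forms vanish on the real chambers.
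\end{proof}

We write $(M,\ff)$ for the pair $\bM_L$, transported by the lemma.

\begin{thm}\label{thm:main}
For every real arrangement, there are mirror equivalences
$$
\cW(M,\ff)\simeq\Coh(\fX)/\cN_L\qquad \cW(M)\simeq\Coh(\fX)/\cK_L
$$
taking the chamber with sign vector $\sigma$ to $\cO(\sigma)$.
\end{thm}

\begin{proof}
Take $E=W$ and $G=\Id$, and fix $C$ above all of the finite $c(F,\sigma)$. Let us see how these numbers change when $a$ moves to a nearby $a'\in\BR^m$.

If $(F,\sigma)$ is feasible for $L$, then $c(F,\sigma)$ stays below $C$, as we see by evaluating at a fixed $p$. If it is not feasible for $L$, then $c(F,\sigma)$ stays above $C$. Indeed, a point $a'+p$ with value at most $C$ has its relevant coordinates bounded away from zero in terms of $C$ alone. For $a'$ close to $a$, the point $a+p\in L$ would have the same signs.

By Lemma~\ref{lem:values}, the pair at level $C$ for $a'$ is therefore a deformation of $\bM_L$. Choose $a'$ so that $L'=a'+W$ is simple. By Proposition~\ref{prop:handles}, the category $\cW(\bM_L)$ is the quotient of $\cW(\bM_{L'})$ by the leaves that are feasible for $L'$ but not for $L$. These include every chamber of $L'$ whose sign vector is not a tope of $L$, and every tope of $L$ is a tope of $L'$. So Proposition~\ref{prop:simple} and Lemma~\ref{lem:koszul} give
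$$
\cW(\bM_L)\simeq\Coh(\fX)/\cN_L
$$
with each feasible leaf $\Lambda_F(\sigma)$ going to $\cO_F(\sigma)$ up to shift. The leaves with $F=0$ are the real chambers, and we grade them so that there is no shift.

By (W3) and Proposition~\ref{prop:handles}, removing the stop divides by the feasible $\cO_F(\sigma)$ with $F$ a nonzero face of $W$. The infeasible ones already lie in $\cN_L$. Together with Lemma~\ref{lem:stein}, this gives the second equivalence.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:m0n}
Write $M_{0,n+3}$ as the space of distinct points $s_0,\ldots,s_{n+1}\in\BC$ with $s_0=0$ and $s_1=1$. The coordinates are the differences $s_j-s_i$, for $i<j$ with $(i,j)\neq(0,1)$, so that $m=n(n+3)/2$. For $n\geq2$, the arrangement is not simple.

A sign vector is a tournament on $\{0,\ldots,n+1\}$ containing the edge $0\to1$, and it is a tope if and only if it is transitive. The minimal nonzero faces of $W$ are the directed cuts with $0$ and $1$ on the same side. Thus $\cW(M_{0,n+3})$ is the quotient of $\Coh([\BA^m/\mu_2^m])$ by two families of objects:

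1) the line bundle $\cO(\sigma)$, for each tournament $\sigma$ containing a directed cycle;

2) the sheaf $\cO(\sigma)/(t_e\,|\,e\in\Gamma)$, for each such cut $\Gamma$ whose edges are all directed the same way by a tournament $\sigma$.
\end{example}

Finally, given positive integers $r_1,\ldots,r_m$, let $\tilde M\to M$ be the cover obtained by extracting an $r_i$th root of each $z_i$. Give it the pulled back Liouville structure and grading. Set $\tilde\fX=[\BA^m/\prod_i\mu_{2r_i}]$. Let $\tilde\cK_L$ be generated by the cyclic modules defining $\cK_L$, with their generators placed in all degrees of $\prod_i\BZ/2r_i$ lifting the given degree $\sigma$.

\begin{corollary}\label{cor:covers}
There is an equivalence $\cW(\tilde M)\simeq\Coh(\tilde\fX)/\tilde\cK_L$.
\end{corollary}

\begin{proof}
Every space in the proof of Theorem~\ref{thm:main} maps to $(\BC^\times)^m$, so we may pull back the cover throughout. The deformations and Weinstein structures lift, and the cocores and linking disks upstairs are all of the lifts of those downstairs. In Lemma~\ref{lem:torus}, the $i$th cylinder now has $2r_i$ stops. Its $2r_i$ rays give the free $\BZ/2r_i$-graded modules over $k[t_i]$, and the lifts of the two lines give the simple modules of each parity. The rest of the argument is unchanged.
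\end{proof}

For instance, take the real arrangement $\{z_i=0\}$, $\{z_i=z_j\}$ in $\BC^n$, and extract $r$th roots of the $z_i$. We obtain the complement of the reflection arrangement of the complex reflection group $G(r,1,n)$, which has no real form when $r,n\geq3$.

\end{document}
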